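\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\ssm}{\smallsetminus}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Finite depth foliations transverse to pseudo-Anosov flows]{Constructing finite depth foliations transverse to pseudo-Anosov flows}
\author{Claude}
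\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a closed surface almost transverse to a pseudo-Anosov flow on a closed oriented $3$--manifold can be completed to an almost transverse foliation of finite depth. The answer is a homological condition on subgroups generated by closed orbits. It does not depend on the surface, it is invariant under finite covers, and it gives the least depth up to a factor of four and an additive constant. We also remove the atoroidal hypothesis from the depth one theorem of Huang and Taylor, and we show that the condition can fail on a hyperbolic manifold even when the flow has an almost transverse surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gabai's sutured hierarchies turn a taut surface in an irreducible $3$--manifold $M$ into a collection of leaves of a finite depth foliation \cite{Gab}. When $M$ is atoroidal, largely unpublished work of Gabai and Mosher then supplies an almost transverse pseudo-Anosov flow (see \cite{Mos96,LT}). The reverse problem starts from a flow $\phi$ and an almost transverse surface $S$, and asks for the foliation. Huang and Taylor solved it in depth one \cite{HT}. For $M$ closed and atoroidal, they proved that $S$ is the set of compact leaves of an almost transverse depth one foliation exactly when some class in $H^1(M\ssm S)$ is positive on all closed orbits missing $S$. They also proved that the nonnegative classes are the ones represented by almost transverse laminations.

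\smallskip
In this paper we solve the problem for finite depth foliations, with no assumption of atoroidality or transitivity. The group $H^1(M\ssm S)$ has to be replaced by the cohomology of smaller subgroups of $\pi_1(M)$. For a rectangle $R$ in the orbit space of $\phi$, let $P_R$ be the set of $g\in\pi_1(M)$ such that $gR$ crosses $R$ as a Markov rectangle crosses its predecessor (see Section~\ref{sec:rect}). Each $g\in P_R$ is represented by a closed orbit $\gamma_g$ through $R$, possibly traversed several times. A \emph{horseshoe} is a nonempty finite subset $F$ of some $P_R$. We call $F$ \emph{obstructed} if the only homomorphism $\langle F\rangle\to\Z$ that is nonnegative on $F$ is zero. By linear programming duality, this means that some positive word using every element of $F$ lies in the commutator subgroup of $\langle F\rangle$.

We say that $S$ is \emph{completed} to a foliation if it is a union of leaves. A leaf $L$ is \emph{proper} if it does not accumulate on itself; in that case $\ol L\ssm L$ is closed.

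\begin{theorem}\label{thm:main}
Let $\phi$ be a pseudo-Anosov flow on a closed oriented $3$--manifold $M$, and let $S$ be a closed, possibly empty, almost transverse surface. The following are equivalent.
\begin{enumerate}
\item $S$ can be completed to an almost transverse foliation of finite depth.
\item $\phi$ is almost transverse to a foliation all of whose leaves are proper.
\item No horseshoe of $\phi$ is obstructed.
\item No horseshoe whose closed orbits are disjoint from $S$ is obstructed.
\end{enumerate}
\end{theorem}

Conditions (2) and (3) do not mention $S$. Thus, once $\phi$ is almost transverse to one finite depth foliation, \emph{every} almost transverse surface can be completed to one.

The same data control the depth. For any $F\subset P_R$, let $F'\subset F$ be the set of elements killed by every homomorphism $\langle F\rangle\to\R$ that is nonnegative on $F$, and let $F^{(k)}$ be the result of applying this operation $k$ times. Define $\ell(\phi)$ to be the least $k$ such that $P_R^{(k)}=\emptyset$ for all $R$. Define $d(\phi,S)$ to be the least depth of an almost transverse foliation completing $S$. Either number may be infinite.

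\begin{theorem}\label{thm:depth}
In the setting of Theorem~\ref{thm:main},
\[\ell(\phi)-1\le d(\phi,S)\le 4\ell(\phi)+4.\]
\end{theorem}

We do not determine $d(\phi,S)$ exactly, and the foliation we build may have compact leaves other than $S$.

The foliation is built one depth at a time. A \emph{level} over a transverse lamination $\LL$ is a surface $\Sigma$, properly embedded in $M\ssm\LL$, such that $\LL\cup\Sigma$ is again a transverse lamination. A \emph{tower} is a lamination obtained from the empty one by adding finitely many levels. The next result says which classes can occur at each stage.

\begin{theorem}\label{thm:class}
Let $\LL$ be a tower transverse to an almost pseudo-Anosov flow on a closed oriented $3$--manifold $M$, let $U=M\ssm\LL$, and let $\eta\in H^1(U;\Z)$. Allow the flow to be blown up and down inside $U$. Then:
\begin{enumerate}
\item $\eta$ is dual to a level over $\LL$ if and only if it is nonnegative on the closed orbits in $U$.
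\item $\eta$ is represented by a map $U\to\R/\Z$, strictly increasing along the flow, whose fibers extend $\LL$ to a transverse foliation if and only if it is positive on the closed orbits in $U$.
\end{enumerate}
\end{theorem}

For $\LL=\emptyset$ this is Mosher's transverse surface theorem \cite{Mos92} together with Fried's criterion for cross sections \cite{Fri82}. For $\LL=S$ it is the depth one theorem of \cite{HT}, now for all closed oriented manifolds (see Remark~\ref{rmk:depthone}).

\begin{remark}[Connections to the literature]
The proof in \cite{HT} uses veering triangulations, which require transitivity. Ours uses circle-valued Lyapunov functions, in the tradition of Conley \cite{Con} and Fried \cite{Fri82}; see \cite{FKLZ} and Marty's classification of partial cross sections \cite{Mar}. The idea of reading a dynamic blowup from an ordering of prongs in a $\Z$--cover is Mosher's \cite{Mos91,Mos92}, and Lemma~\ref{lem:tree} is a form of his combinatorial construction. Spinning and cutting along product annuli come from \cite{Gab}.

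For flows without perfect fits, Yu Huang \cite{Hua} aligns product annuli with the flow, which is the second step of a flow version of a sutured hierarchy. Subgroups carried by subgraphs of a Markov graph were used by Liu \cite{Liu}. Goodman \cite{Goo} characterized the Morse--Smale flows that have transverse foliations. Condition (3) is a signed analogue of local indicability, as in \cite{BH}.
\end{remark}

\subsection*{Applications}
\subsubsection*{Finite covers}
A foliation of a finite cover need not descend, but nonnegative homomorphisms can be transferred.

\begin{corollary}\label{cor:cover}
If the lift of $\phi$ to a finite cover of $M$ is almost transverse to a finite depth foliation, then so is $\phi$.
\end{corollary}

\subsubsection*{Surfaces that cannot be completed}
In view of Gabai's theorem, one might hope that the conditions of Theorem~\ref{thm:main} always hold when $M$ is atoroidal and $S\ne\emptyset$. They do not.

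\begin{theorem}\label{thm:example}
There is a pseudo-Anosov flow on a closed hyperbolic $3$--manifold that has a nonempty closed almost transverse surface but is not almost transverse to any finite depth foliation.
\end{theorem}

\section{Background}

Throughout, $M$ is closed, connected and oriented, and a tilde denotes a lift or preimage in the universal cover $\wt M$. The facts in Sections~\ref{sec:apa} and~\ref{sec:rect} are standard; see \cite{BM,FM} and \cite[Section 3]{LMT}.

\subsection{Almost pseudo-Anosov flows}\label{sec:apa}
Let $\psi$ be a dynamic blowup, possibly trivial, of a pseudo-Anosov flow $\phi$. Let $\Omega$ be the preimage of the singular orbits under the blowdown map. We parametrize $\psi$ so that the blowdown preserves time, and we identify the two flows off $\Omega$. The closed orbits in $\Omega$ are called \emph{special}. The orbit space of $\psi$ is a plane, in which stable and unstable rays are properly embedded. Closed orbits have infinite order in $\pi_1(M)$.

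A special orbit $\gamma$ has arbitrarily thin \emph{tubes}. These are closed solid tori $V$ whose meridian disks are transverse to the flow. A meridian disk contains $2n\ge4$ \emph{prongs}, alternately stable and unstable, which cut it into hyperbolic \emph{quadrants}. The return map permutes the prongs by a rotation. We also use the word prong for the corresponding half-leaf or blowup annulus. A forward (resp.\ backward) half-orbit contained in $V$ lies on $\gamma$ or on a stable (resp.\ unstable) prong.

A \emph{blowup tree} at $\gamma$ is a rotation invariant, directed, planar tree whose legs are the prongs, with stable legs directed inward and unstable legs outward. Each vertex must have valence at least four, with incoming and outgoing edges alternating around it. Each complementary region is then bounded by a directed path from a stable leg to an adjacent unstable leg. Every blowup tree is realized by a further blowup supported in $V$; its vertices suspend to special orbits and its interior edges to blowup annuli. Conversely, any set of blowup annuli can be collapsed.

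\subsection{Rectangles}\label{sec:rect}
A \emph{rectangle} in the orbit space $\orb$ of $\phi$ is an embedded square without singular points, foliated horizontally by unstable segments and vertically by stable segments. Write $R<R'$ if some subrectangle is both a vertical strip of $R$ missing its vertical sides and a horizontal strip of $R'$ missing its horizontal sides. This relation is transitive. Set
\[P_R=\{g\in\pi_1(M): R<gR\}.\]
An element $g\in P_R$ fixes a unique point of $R$ and translates the corresponding orbit $\wt\gamma_g$ forward. The image of $\wt\gamma_g/\langle g\rangle$ in $M$ is $\gamma_g$.

A \emph{transverse rectangle} is a small transverse disk in $M\ssm\Omega$ whose lifts project homeomorphically to rectangles. We use uniform hyperbolicity in the following form. For topological pseudo-Anosov flows it follows from the existence of Markov partitions \cite{Iak}.

\begin{enumerate}[label=(X)]
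\item Let $C,C'$ be compact sets in the interiors of transverse rectangles $D,D'$. There is $T$ such that, whenever an orbit segment of length at least $T$ runs from a lift of $C$ to a lift of $C'$, the corresponding lifts of $D,D'$ project to rectangles $R<R'$.
\end{enumerate}

\subsection{Transverse laminations}\label{sec:lam}
Laminations and foliations are $C^0$. A lamination is \emph{transverse} to $\psi$ if $M$ is covered by flow boxes $D^2\times I$ in which its plaques are horizontal. It is then cooriented by the flow. Compact leaves have depth $0$, and a leaf $L$ has depth at most $k$ if every leaf in $\ol L\ssm L$ has depth less than $k$. Adding a level raises the depth by at most one. Leaves of finite depth are proper, because by Baire's theorem a nonproper leaf shares its closure with another leaf.

Fix a transverse lamination $\LL$ and let $U=M\ssm\LL$. Let $K$ be the union of the orbits that miss $\LL$. For $x\in U$, let $t_+(x),t_-(x)\in(0,\infty]$ be the forward and backward times needed to reach $\LL$. These functions are continuous because crossing $\LL$ is an open condition. The sets
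\[W_T=\{x\in U: t_+(x)\ge T,\ t_-(x)\ge T\}\]
are compact and form a neighborhood basis of $K$. Put
\[w=\frac1{t_+}-\frac1{t_-}.\]
Its derivative along the flow is $\dot w=t_+^{-2}+t_-^{-2}$, which vanishes exactly on $K$. We also use the continuous function
\[
\theta_T=\begin{cases}\max(0,T-t_-)-\max(0,T-t_+)&\text{if } t_++t_-\ge 2T,\\ (t_+-t_-)/2&\text{otherwise.}\end{cases}
\]
Flowing $x$ for time $\theta_T(x)$ takes it to the nearest point of $W_T$ on its orbit in $U$. If there is no such point, it takes $x$ to the midpoint of that orbit.

If a blowup annulus meets $\LL$, then all of its interior orbits do. This is clear when a boundary orbit meets $\LL$. Otherwise, the set of interior orbits meeting $\LL$ is open and closed. We call $\LL$ \emph{tight} if it meets every blowup annulus. We can always arrange this by collapsing the annuli that lie in $U$. When $\LL$ is tight, $K\cap\Omega$ is a finite union of special orbits.

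The next lemma uses the familiar description of shadows of transverse surfaces (compare \cite{CLR}).

\begin{lemma}\label{lem:planes}
Let $\LL$ be a tower. Then its leaves lift to planes, and each component $\wt U$ of the preimage of $U$ is simply connected and meets each orbit in a connected set.
\end{lemma}

\begin{proof}
We induct on the number of levels. Let $\lambda\subset\wt U$ be a lift of a component of the next level. It separates $\wt U$ and orbits cross it in only one direction, so each orbit meets it at most once. Hence $\lambda$ has at most one plaque in each lifted flow box. So it is properly embedded in $\wt M$, separates $\wt M$, and embeds as an open subset of the orbit space of $\psi$. Moreover, there is $\epsilon>0$ such that every orbit passing within $\epsilon$ of $\lambda$ crosses it.

Let $X_-$ be the closed set of orbits lying entirely on the negative side of $\lambda$. Suppose that $p\in X_-$ and that $q$ comes arbitrarily close to the orbit $p$ at arbitrarily late times. Then $q$ is on the negative side at arbitrarily late times, so $q\in X_-$. If $p\not\subset\wt\Omega$, this applies to all $q$ on a stable ray from $p$ that avoids $\wt\Omega$. Indeed, these orbits are asymptotic to $p$ for $\phi$, so for $\psi$ they either approach $p$ away from $\wt\Omega$ or converge with $p$ to one special orbit. If $p\subset\wt\Omega$, the same observation and closedness let us follow the blowup tree backward within $X_-$ until we reach a stable leg.

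Thus $X_-$ has no bounded component. The same holds on the positive side, so $\lambda$ is a plane. Cutting $\wt U$ along a locally finite family of separating planes gives simply connected pieces. An orbit that leaves one of them cannot return.
\end{proof}

\section{From height functions to transverse surfaces}

Fix $\psi$ and $\LL$ as above, and a class $\eta\in H^1(U;\Z)$. Let $\wh U\to U$ be the associated $\Z$--cover, with deck generator $\tau$. A hat denotes a lift or preimage in $\wh U$. A real function $h$ on a $\tau$--invariant set is \emph{equivariant} if $h\circ\tau=h+1$.

\subsection{Admissible maps}
A continuous map $f\colon U\to\R/\Z$ is \emph{admissible} if it has a continuous derivative along the flow and $\dot f\ge\dot w$. Its \emph{critical values} are its values at points where $\dot f=0$. All such points lie in $K$.

\begin{lemma}\label{lem:level}
If $f$ is admissible and $Z$ is a finite set of noncritical values, then $f^{-1}(Z)$ is a level over $\LL$. If $f$ has no critical values, its fibers extend $\LL$ to a transverse foliation.
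\end{lemma}

\begin{proof}
Near a point where $\dot f>0$, the fibers are graphs in a flow box. Next consider a flow box around a point of $\LL$, disjoint from $K$, and a gap $D^2\times(a,b)$ between two plaques. On the gap, $f$ lifts to a real function. Since $\dot f\ge\dot w$, this function maps each vertical segment homeomorphically onto $\R$, so its fibers are graphs over all of $D^2$. The same is true near the plaque in a gap bounded on only one side. The plaques and these graphs form an ordered family of disjoint continuous graphs filling a neighborhood of the point. Indexing each graph by its height over the center of $D^2$ gives the required chart.
\end{proof}

\begin{lemma}\label{lem:lyap}
Let $E\subset K$ be a compact set meeting every orbit segment in $K$ of some fixed length. Let $h\colon\wh E\to\R$ be locally constant and equivariant. Suppose there is $T$ such that $h(x)\le h(\psi_tx)$ whenever $t\ge T$ and both points lie in $\wh E$.

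Then there are an admissible $f$ representing $\eta$ and a nonempty finite set $Z$ of noncritical values such that $h$ is constant along the lifts of every orbit of $K$ that misses $f^{-1}(Z)$. If there is no such orbit, then $f$ has no critical values.
\end{lemma}

\begin{proof}
Let $T_0$ be the fixed length and put $T_1=T+T_0$. The set $H$ of values of $h$ is finite modulo $\Z$. The compact sets $A_c=\psi_{[0,T_0]}(h^{-1}(c))$, for $c\in H$, cover $\wh K$. They satisfy $\psi_{T_1}(A_c)\cap A_{c'}=\emptyset$ for $c'<c$. Thicken them, $\tau$--equivariantly, to a locally finite family of open sets $O_c\subset\wh U$ with the same property. Take an equivariant partition of unity $\rho_c$ on their union, with $\rho_c$ positive exactly on $O_c$, and put $\zeta_0=\sum c\rho_c$. Then
\[\zeta_0(x)\le\zeta_0(\psi_{T_1}x),\]
and equality forces $x$ to lie in a single $O_c$, so that $\zeta_0(x)=c$. Near $\wh K$ define
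\[\zeta_1=\frac1{T_1}\int_0^{T_1}\zeta_0\circ\psi_t\,dt,\qquad \zeta_2=\frac1{T_2}\int_0^{T_2}\zeta_1\circ\psi_t\,dt,\]
where $T_2\ge T_1$. Both functions are nondecreasing along the flow.

Suppose $\dot\zeta_2(x)=0$. Then $\zeta_1$ is constant on $\psi_{[0,T_2]}x$. So $\zeta_0$ takes values in $H$ on this segment, and is therefore a constant $c$ there. It follows that $\zeta_2(x)=c$ and that $x$ lies only in $O_c$. Hence the critical values of $\zeta_2$ lie in $H$, and $h$ is constant along any orbit on which $\zeta_2$ is constant. If $\zeta_1$ is constant on no orbit of $\wh K$, we use compactness to choose $T_2$ so large that $\dot\zeta_2>0$ on $\wh K$.

Using a partition of unity, extend $\zeta_2$ from a smaller neighborhood of $\wh K$ to an equivariant function on $\wh U$ with continuous flow derivative. It descends to a map $f_0\colon U\to\R/\Z$ representing $\eta$. The function $b=\max(0,-\dot f_0)$ vanishes on some $W_{T_3}$. Put
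\[f(x)=f_0(x)+w(x)+\int_{\theta_{T_3}(x)}^0 b(\psi_tx)\,dt.\]
Then $\dot f=\dot f_0+\dot w+b\ge\dot w$, and $f=f_0$ on $K$.

Choose $Z$ so that each complementary arc contains at most one critical value. Along an orbit of $K$ missing $f^{-1}(Z)$, the lift of $f$ is monotone and stays over one such arc. Its two limits are critical values, so it is constant. The last assertion follows from the choice of $T_2$.
\end{proof}

\subsection{Height functions and blowups}\label{sec:heights}
Now suppose that $\LL$ is tight. A system of \emph{gates} is a finite family of disjoint compact transverse disks in $M\ssm\Omega$ such that every orbit of $K\ssm\Omega$ crosses the interior of one of them. Let $Q$ be the intersection of $K$ with the gates. The points of $Q$ on an orbit are its \emph{visits}. Around the special orbits in $K$, choose disjoint tubes in $U$ that miss the gates. The part of $K$ outside the interiors of the tubes is compact, so there is $T_0$ with the following property.

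\begin{enumerate}[label=(G)]
\item An orbit segment in $K$ without visits lies in a single tube, apart from end pieces of length $T_0$.
\end{enumerate}

A prong of a special orbit $\gamma\subset K$ is \emph{occupied} if it contains an orbit of $K\ssm\Omega$. Suppose that $\eta(\gamma)\ge0$ for all such $\gamma$. A \emph{height function} for $\eta$ consists of a locally constant equivariant function $h\colon\wh Q\to\R$, together with an equivariant choice of numbers $h(p)$ for the lifted occupied prongs $p$ of those $\gamma$ with $\eta(\gamma)=0$. For some $T$, we require:
\begin{enumerate}[label=(H\arabic*)]
\item $h(x)\le h(y)$ if $y$ is a visit at least time $T$ after the visit $x$;
\item $h(x)\le h(s)$ if $x$ lies on the stable prong $s$, and $h(u)\le h(y)$ if $y$ lies on the unstable prong $u$;
\item $h(s)\le h(u)$ if $s$ is stable, $u$ is unstable, and they are adjacent.
\end{enumerate}
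A \emph{run} is a maximal interval of consecutive prongs of equal height in a meridian disk.

\begin{lemma}\label{lem:tree}
Let $h$ be a rotation invariant function on all the prongs in a meridian disk, satisfying (H3). There are a blowup tree and an invariant extension of $h$ to its vertices such that $h$ increases strictly along interior edges and weakly along legs. If $h$ is not constant, then no vertex $v$ has legs of height $h(v)$ in two distinct runs that are related by rotation.
\end{lemma}

\begin{proof}
If $h$ is constant, use the tree with one vertex. Otherwise choose $c$ between the extreme values of $h$ and not itself a value, and create a root of height $c$. The prongs fall into maximal intervals on which alternately $h>c$ and $h<c$. By (H3), the former begin and end with unstable prongs and the latter with stable prongs.

Attach an outgoing edge to the root for each interval $J$ with $h>c$. If $J$ is a single prong, this edge is a leg. Otherwise, end it at a new vertex whose height $t$ is the least height of a stable prong in $J$. By (H3), all prongs of $J$ have height at least $t$. Attach the stable prongs of height $t$ in $J$ to this vertex. They cut $J$ into subintervals that begin and end with unstable prongs and whose stable prongs are higher than $t$. Attach an outgoing edge for each subinterval and repeat. Treat the intervals with $h<c$ symmetrically.

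Edges alternate at every vertex, and every vertex other than the root has valence at least four. If the root has valence two, erase it. The construction is rotation invariant and has the stated monotonicity. Finally, the legs of height $h(v)$ at $v$ lie in just one of the initial intervals, and a nontrivial rotation moves each initial interval off itself.
\end{proof}

\begin{proposition}\label{prop:step}
Suppose that $\eta$ has a height function. After blowing up inside the tubes, there is an admissible $f$ representing $\eta$ and a level $\Sigma$, consisting of finitely many fibers of $f$, such that $\LL\cup\Sigma$ is tight. The union $K'$ of the orbits missing $\LL\cup\Sigma$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each special orbit $\beta\subset K'$ arises from a special orbit $\gamma\subset K$ with $\eta(\gamma)=0$.
\item Along each lifted orbit of $K'\ssm\Omega$, all visits and all prongs containing the orbit have the same height.
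\item At each lift of $\beta$, the prongs occupied for $K'$ have equal heights. If $\gamma$ has a prong that is unoccupied for $K$, then no two of them lie in distinct runs related by rotation.
\item If $K'=\emptyset$, then $f$ has no critical values.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma\subset K$ be special with $\eta(\gamma)=0$. Its tube lifts homeomorphically to $\wh U$. Equivariantly give the unoccupied stable prongs a very low height and the unoccupied unstable prongs a very high one. Blow up $\gamma$ along the tree of Lemma~\ref{lem:tree}. Do this for all such $\gamma$, and let $K^\sharp$ be the union of the orbits of the new flow that miss $\LL$. Property (G) still holds for $K^\sharp$.

For each special orbit $\beta\subset K^\sharp$, choose a small disk $d_\beta$ centered on $\beta$ and contained in a meridian disk of the tube. Let
\[E=Q\cup\bigcup_\beta(d_\beta\cap K^\sharp).\]
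Extend $h$ to $\wh E$ so that it is constant on each lifted disk. Use the height of the corresponding vertex when $\eta(\beta)=0$, and any equivariant values when $\eta(\beta)>0$.

\begin{claim}
If the disks are small enough, then $h(x)\le h(y)$ whenever $y\in\wh E$ follows $x\in\wh E$ on an orbit and at least one of the two is not in $\wh Q$.
\end{claim}

First take $x\in\wh Q$ and $y\notin\wh Q$. Suppose the inequality fails for arbitrarily small disks. Then there are orbit segments from $x_n\in\wh Q$ to $y_n$, where $y_n$ converges to the center of a fixed lift of some $d_\beta$, with $h(x_n)>h(y_n)$. By (H1), we may replace $x_n$ by a later visit and assume that the segments have no visits after time $T$. Their lengths tend to infinity. By (G), from time $T+T_0$ on they lie over the tube containing $\beta$.

If $\eta(\beta)>0$, the segments wind around the tube more and more, so $h(x_n)\to-\infty$. This is a contradiction. If $\eta(\beta)=0$, the lifted tube is compact, so a subsequence of $x_n$ converges to a point $x\in\wh Q$ on an occupied stable prong $s$. For large $n$ we have $h(x_n)=h(x)\le h(s)$. Inside the tube, the segment lies on $s$ or in a complementary region of the tree adjacent to $s$. So $\beta$ corresponds to a vertex on a directed path starting at $s$. Hence $h(s)\le h(y_n)$, which is again a contradiction. The case $x\notin\wh Q$, $y\in\wh Q$ is symmetric.

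Now suppose that neither point is in $\wh Q$. If there is a visit between them, combine the two previous cases. If not, then for small disks (G) puts the whole segment over one tube. If $\eta$ is positive on that tube, the segment winds around it a positive number of times and $h$ increases. If $\eta$ is zero on it, then as the disks shrink, such segments subconverge to concatenations of complete orbits in the tube. These are directed paths in the tree, along which $h$ does not decrease. This proves the claim.

\smallskip
Every orbit of $K^\sharp$ crosses the interior of a gate or of some $d_\beta$, so it does so in bounded time. Apply Lemma~\ref{lem:lyap} and let $\Sigma=f^{-1}(Z)$. Then $h$ is constant on $\wh E$ along each lifted orbit of $K'$. This gives (a), and (d) is part of the lemma. An interior orbit of a new annulus meets disks of two different heights, so it crosses $\Sigma$. Thus $\LL\cup\Sigma$ is tight.

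Finally, let $x$ be a visit of a lifted orbit of $K'$ lying on a stable prong $s$, attached to the vertex $v$. The orbit meets the disk at $v$, so
\[h(x)\le h(s)\le h(v)=h(x).\]
The same holds for unstable prongs. This gives (b) and, with Lemma~\ref{lem:tree}, also (c).
\end{proof}

\section{From nonnegative classes to height functions}\label{sec:graph}

Let $\LL$ be a tight tower. We build a finite directed graph $\Gamma$, with a map to $U$, that records the orbits of $K$. Let $\wt\Gamma$ denote its pullback to $\wt M$.

\subsection{The graph}
Every orbit of $K\ssm\Omega$ leaves the tubes, so by compactness there is a system of gates. We choose each gate in the interior of a transverse rectangle contained in $U$, and then shrink the tubes to miss the gates. Let $T$ be given by (X) for all pairs of slightly enlarged gates, and set $T_1=T+T_0$.

The graph has a vertex in each gate, and a vertex on each occupied prong, inside the tube. There are four kinds of edges, depending on constants $n_0$ and $T_2$ chosen below.
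\begin{enumerate}[label=(E\arabic*)]
\item At each occupied prong there is a loop running once around it in the direction of the flow.
\item Let $x$ be a visit whose forward orbit stays in a tube from time $T_1$ on. There is an edge from its gate to the stable prong containing it. This edge follows the orbit for time $T_1$ and then moves a bounded distance in the prong. Symmetrically, there are edges from unstable prongs to gates.
\item For each quadrant between occupied prongs $s$ and $u$, there is an edge from $s$ to $u$ that winds $n_0$ times around the quadrant.
\item Each orbit segment of $K$ between visits, with length in $[T,T_2]$, gives an edge between the corresponding gates.
\end{enumerate}
We keep one edge from each homotopy class, so $\Gamma$ is finite by compactness. By (E1), each lifted occupied prong contains a directed \emph{line} of $\wt\Gamma$. A directed cycle containing no gate is a multiple of a prong loop.

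A subgraph $\Gamma'\subset\Gamma$ \emph{carries} $K$ if the following hold in $\wt M$.
\begin{enumerate}[label=(C\arabic*)]
\item If $y$ is a visit at least time $T$ after the visit $x$, there is a nontrivial directed path in $\wt\Gamma'$ from the gate of $x$ to the gate of $y$.
\item The line of each occupied prong lies in $\wt\Gamma'$. If a visit lies on a stable prong, there is a directed path in $\wt\Gamma'$ from its gate to the line of that prong. The symmetric statement holds for unstable prongs.
\item If $s$ and $u$ are adjacent occupied prongs, with $s$ stable, there is an edge of $\wt\Gamma'$ from the line of $s$ to the line of $u$.
\end{enumerate}
This definition still makes sense, with the same gates and the same $\Gamma$, after $K$ has been reduced by blowing up and adding levels. If the empty graph carries $K$, then $K\subset\Omega$. Indeed, by (G) any other orbit has infinitely many visits or lies on a prong.

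\begin{proposition}\label{prop:graph}
For suitable $n_0$ and $T_2$, the graph $\Gamma$ carries $K$ and has the following property. Let $R$ be the rectangle of a lifted gate, and let $g\in\pi_1(M)$ be represented by a directed cycle based at that gate. Then $g\in P_R$, and $\gamma_g$ lies in $U$ and is homotopic in $U$ to the cycle.
\end{proposition}

\begin{proof}
We first choose $n_0$ so that every nontrivial directed path between lifted gates gives rectangles $R<R'$. By transitivity of $<$ and by (X), we need only consider paths that enter a stable prong $s$, cross a quadrant, and leave along an unstable prong $u$. Let $x\in s$ and $y\in u$ be the visits defining the first and last edges. Let $g$ generate the stabilizer of the quadrant and translate forward. For large $n$, the unstable leaf of $x$ meets the stable leaf of $g^ny$ in an orbit that passes very close to $x$ and, much later, very close to $g^ny$. So (X) gives $R<g^nR'$. Up to deck transformations and powers of $g$, there are only finitely many pairs of edges to consider. A sufficiently large $n_0$ therefore works.

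Thus a directed cycle at a gate represents some $g\in P_R$. Let $\wt U$ be the component containing the lifted gate. It is $g$--invariant, and $\wt\gamma_g$ meets it in a $g$--invariant set. By Lemma~\ref{lem:planes}, $\wt\gamma_g\subset\wt U$. Since $\wt U$ is simply connected, $\gamma_g$ is homotopic in $U$ to the cycle.

For (C1), subdivide the segment at visits into pieces of length at least $T$ that cannot be subdivided further in this way. By (G), each piece lies in one tube apart from end pieces of length $T_1$. Consider a sequence of such pieces with lengths tending to infinity. Along a subsequence, they lie in one quadrant and wind around it more and more. Their endpoints converge to visits as in (E2), lying on the two prongs of that quadrant. So for large $T_2$, every piece longer than $T_2$ is homotopic to a directed path made of edges (E1)--(E3). The remaining pieces are edges (E4).

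For (C2), use (C1) to pass to the last visit, if that visit is at least time $T$ later. Then (G) and (E2) apply. Property (C3) is (E3).
\end{proof}

\subsection{Nonnegative cocycles}
The following lemma is well known; compare \cite[Lemma 5.10]{LMT20}.

\begin{lemma}\label{lem:cocycle}
Suppose that a real cohomology class on a finite directed graph is nonnegative on directed cycles. Then it is represented by a nonnegative cocycle that vanishes exactly on the edges lying in directed cycles of weight zero.
\end{lemma}

\begin{proof}
Take any representative, and let $m(v)$ be the least weight of a directed path, possibly trivial, ending at $v$. Subtracting the coboundary of $m$ gives a nonnegative cocycle. Choose a function on the vertices that is constant on the strongly connected components of the subgraph of zero edges and increases along the other zero edges. Add a small multiple of its coboundary.
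\end{proof}

Suppose that $\Gamma'$ carries $K$ and that $c\ge0$ is a cocycle on $\Gamma'$. We say that a height function for $\eta$ is \emph{induced by $c$} if $c$ agrees with $\eta$ on the loops of occupied prongs, and the change in height along each path in (C1)--(C3), when defined, is the $c$--weight of that path.

\begin{lemma}\label{lem:zero}
If Proposition~\ref{prop:step} is applied to a height function induced by $c$, then the union of the edges with $c=0$ carries $K'$.
\end{lemma}

\begin{proof}
Prongs occupied for $K'$ are occupied for $K$. If two of them are adjacent at a special orbit of $K'$, they were adjacent before the blowup. So $\Gamma'$ carries $K'$. By (a)--(c), all the loops and paths required for $K'$ have weight zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Up to positive multiples and homotopy in $U$, blowing up or down in $U$ does not change the set of closed orbits in $U$. So both conditions are necessary.

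Conversely, make $\LL$ tight and suppose that $\eta$ is nonnegative. By Proposition~\ref{prop:graph}, its pullback to $\Gamma$ is nonnegative on directed cycles. Let $c$ be the cocycle from Lemma~\ref{lem:cocycle}. On the pullback of $\Gamma$ to $\wh U$, it is the coboundary of an equivariant function. Assign to each visit the value at its gate, and to each relevant prong the value at its vertex. Then (C1)--(C3) imply (H1)--(H3), and we have a height function induced by $c$. Proposition~\ref{prop:step} gives an admissible $f$ representing $\eta$. Any noncritical fiber of $f$ is a level dual to $\eta$.

If $\eta$ is positive, then $c$ has no zero edges. By Lemma~\ref{lem:zero} and (a), $K'=\emptyset$. So $f$ has no critical values, and Lemma~\ref{lem:level} gives the foliation.
\end{proof}

\begin{remark}\label{rmk:depthone}
Let $\LL=S\ne\emptyset$. The new leaves in Theorem~\ref{thm:class} have depth at most one. In (1), discarding the compact ones gives a lamination with compact leaves exactly $S$. In (2), the map is a fibration, so new compact leaves occur only in components of $U$ on which $\eta=0$. Such a component contains no closed orbit, and we may replace $\eta$ there by any nonzero class. Hence a positive class yields a depth one foliation with compact leaves exactly $S$.
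\end{remark}

\section{Extending classes across product regions}

Horseshoes will give us classes defined only near $K$, while Proposition~\ref{prop:step} needs a class on $U$. The obstruction to extending comes from compact surfaces $C$ such that $C\times\R$ is a union of orbits in $U$, because a class on $U$ must vanish on $\partial C$. We remove this obstruction by adding two levels.

\begin{proposition}\label{prop:extend}
Let $\alpha$ be an integral class on a neighborhood of $K$ that vanishes on every loop that is nullhomotopic in $M$. One can add two levels to $\LL$, without changing $\psi$ or $K$, so that some integral class on the new complement agrees with $\alpha$ near $K$.
\end{proposition}

\begin{proof}
The set $B=w^{-1}(0)\ssm K$ is a surface. It consists of the midpoints of the orbits of finite length in $U$. The union of these orbits is $B\times\R$, with $w$ as second coordinate.

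Choose $T$ so that $\alpha$ is defined on a neighborhood of $W_T$. The set $B\cap\{T\le t_+\le T+1\}$ is compact. So there is a subsurface $B_0$, closed in $B$ and with compact boundary, that contains $B\cap\{t_+\le T\}$ in its interior and is contained in $\{t_+\le T+1\}$. We obtain a decomposition into closed sets
\begin{equation}\label{eq:split}
U=N\cup(B_0\times\R),\qquad N\cap(B_0\times\R)=\partial B_0\times\R,
\end{equation}
where $N$ is a neighborhood of $K$. Flowing for time $\theta_T$ maps $N$ into $W_T$ and is the identity near $K$. Pulling back by this map, we may regard $\alpha$ as a class on $N$, still vanishing on loops that are nullhomotopic in $M$.

Call a circle \emph{essential} if it is not nullhomotopic in $M$. A compact planar surface with one essential boundary circle must have a second one.

\subsubsection*{Twisting}
Let $\nu\colon B_0\to\R/\Z$ be continuous and zero on $\partial B_0$. Extend it to be constant along orbits and zero on $N$. Then $f=w+\nu$ is admissible and vanishes on $K$. So $f^{-1}(1/2)$ is a level, and adding it does not change $K$.

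The new complement again has a decomposition \eqref{eq:split}. Its first piece is $N\cap\{|w|<1/2\}$. The role of $B_0$ is played by the surface $B_1$ obtained from $f^{-1}(0)$ by deleting the interior of this first piece. To describe $B_1$, put $A_\pm=N\cap w^{-1}(\pm1)$. For each integer $m\ne0$, the flow identifies $N\cap w^{-1}(m)$ with $A_+$ or $A_-$, according to the sign of $m$. Then $B_1$ is the union of these surfaces with the $\Z$--cover of $B_0$ defined by $\nu$. They are glued along the circles $\partial B_0\times\{m\}$ for $m\neq0$, and $\partial B_1=\partial B_0\times\{0\}$.

\subsubsection*{The first level}
Let $a_1,\dots,a_k$ be the circles of $\partial B_0$. Choose $\nu$ to be supported in their collars and to wind $4^i$ times across the collar of $a_i$. The $\Z$--cover of $B_0$ is then trivial. So $B_1$ is made of \emph{pieces}, each with an integer \emph{floor} $m$. On every floor there is a copy of each component of $B_0$, and on floor $m\ne0$ there is a copy of each component of $A_{\operatorname{sign}m}$. With the appropriate sign for $\nu$, crossing a copy of $a_i$ changes the floor by $+4^i$ when we leave $B_0$ and by $-4^i$ when we enter it.

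\begin{claim}
A component $C$ of $B_1$ with an essential boundary circle is not a compact planar surface.
\end{claim}

Suppose that it is. Then its pieces are compact and planar, and their dual graph is a finite tree. We construct an infinite walk without backtracking in this tree, crossing only essential circles. Let $\mathcal G_\pm$ be the bipartite graph whose vertices are the components of $B_0$ and $A_\pm$ and whose edges are the essential $a_i$.

The walk starts on floor $0$ by entering $C$ through the essential boundary circle. It proceeds in phases. A phase begins when we cross a circle $a_i$ whose index exceeds all those crossed before. We maintain the condition that the floor just before this crossing has absolute value at most $\frac12 4^i$. After the crossing, the floor has the sign $\epsilon$ of the jump, and absolute value at least $\frac12 4^i$.

View the crossing as an edge of $\mathcal G_\epsilon$, and continue it to a path without backtracking. This is possible because each piece we enter has another essential boundary circle. Stop when the path is about to use an index larger than $i$, or when it first returns to one of its vertices. Until then, each smaller index is used at most once, so the floor changes by less than $\frac13 4^i$. It therefore keeps the sign $\epsilon$, and the path in $\mathcal G_\epsilon$ does describe a walk in $C$.

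If a larger index is next, a new phase begins. The condition is maintained because $(\frac12+1+\frac13)4^i<\frac12 4^{i+1}$. There are finitely many indices, so in some phase the path closes up an embedded cycle. If the cycle contains $a_i$, its total jump has sign $\epsilon$. If it does not, we may go around it in either direction, and we choose one whose total jump is zero or has sign $\epsilon$. In both cases, the floor has sign $\epsilon$ throughout the first circuit, and hence throughout all later circuits. We can go around the cycle forever. This contradiction proves the claim.

\subsubsection*{The second level}
Twist again, starting from $B_1$. In each compact component of $B_1$ that has nonempty boundary and positive genus, let $\nu$ be dual to a nonseparating simple closed curve. Let $\nu$ be zero elsewhere. The $\Z$--cover of each such component is connected and noncompact. Every component of the cover of a noncompact component is also noncompact. By the claim, every component of the resulting surface $B_2$ with an essential boundary circle is therefore noncompact.

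It follows that $\alpha$ vanishes on each boundary circle of each compact component of $B_2$. On a noncompact component, any class on the boundary extends: take the class dual to a weighted family of proper rays, one from each boundary circle. So $\alpha|_{\partial B_2}$ extends over $B_2$. By Mayer--Vietoris, $\alpha$ extends over the new complement.
\end{proof}

\section{Finite depth foliations and proofs of the main theorems}

\subsection{Necessity}\label{sec:nec}
Let $\FF$ be a foliation transverse to a blowup $\psi$ of $\phi$. Its compact leaves are $\pi_1$--injective by Lemma~\ref{lem:planes}, so it has no Reeb component. By Novikov's theorem, which holds for $C^0$ foliations \cite{Sol}, it has no nullhomotopic closed transversal. Hence every leaf of $\wt\FF$ is properly embedded, separates $\wt M$, and is crossed by orbits in only one direction.

Let $L$ be a proper leaf, let $Y=\ol L\ssm L$, and let $\wt U$ be a component of $\wt M\ssm\wt Y$. The lifts of $L$ in $\wt U$ form a locally finite family of separating surfaces. Counting signed crossings with them defines a homomorphism
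\[\alpha_L\colon\operatorname{Stab}(\wt U)\to\Z.\]
If $g$ translates an orbit in $\wt U$ forward, then $\alpha_L(g)$ is the number of times the corresponding closed orbit crosses $L$.

If all leaves are proper, then for any nonempty compact set $\Lambda$ we can choose $L$ so that it meets $\Lambda$ while $Y$ does not. Indeed, by Zorn's lemma there is a minimal closed saturated set meeting $\Lambda$, and any leaf in it that meets $\Lambda$ will do.

\begin{lemma}\label{lem:nec}
Let $F\subset P_R$, and suppose that $\gamma_g$ misses $Y$ for all $g\in F$. Then there is a homomorphism $\langle F\rangle\to\Z$ sending each $g\in F$ to the number of intersections of $\gamma_g$ with $L$.
\end{lemma}

\begin{proof}
Let $g_1,g_2\in F$. The product structure of $R$ gives an orbit $o$ that is backward asymptotic to $\wt\gamma_{g_1}$ and forward asymptotic to $\wt\gamma_{g_2}$. It also gives an orbit $o'$ going the other way. Both $\wt\gamma_{g_i}$ have uniform neighborhoods disjoint from $\wt Y$. If $o$ crossed a leaf of $\wt Y$, that leaf would separate the two $\wt\gamma_{g_i}$, and $o'$ would cross it in the wrong direction. So $o$ misses $\wt Y$.

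Hence all the $\wt\gamma_g$ lie in one component $\wt U$, which $F$ stabilizes. Now restrict $\alpha_L$ to $\langle F\rangle$.
\end{proof}

We can now prove the implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ of Theorem~\ref{thm:main}. The first and last are immediate. For the middle one, let $F$ be a horseshoe, choose $L$ as above for $\Lambda=\bigcup_{g\in F}\gamma_g$, and apply Lemma~\ref{lem:nec}.

The lemma also gives the lower bound in Theorem~\ref{thm:depth}. Suppose that the closed orbits of $P_R^{(k)}$ miss all leaves of depth less than $k$. Applying the lemma to each leaf of depth $k$ shows that the closed orbits of $P_R^{(k+1)}$ miss those leaves too. So if $\FF$ has depth $d$, then $P_R^{(d+1)}=\emptyset$ and $\ell(\phi)\le d+1$.

\subsection{Sufficiency}
We begin with an observation about graphs.

\begin{lemma}\label{lem:cone}
Let $\Delta$ be a finite, strongly connected, directed graph with a base vertex and at least one edge. Suppose that a homomorphism $\pi_1(\Delta)\to\pi_1(M)$, with image $G$, takes the based directed cycles onto a set $F\subset P_R$. Then $F$ generates $G$. The homomorphisms $G\to\R$ that are nonnegative on $F$ are those that are nonnegative on all directed cycles, and they form a rational polyhedral cone. This cone is nonzero if no finite subset of $F$ is obstructed.
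\end{lemma}

\begin{proof}
Choose directed paths $p_v$ from the base vertex to each vertex $v$, and $q_v$ back. For an edge $e$ from $v$ to $v'$, we have $p_vep_{v'}^{-1}=(p_veq_{v'})(p_{v'}q_{v'})^{-1}$. So $F$ generates $G$. If $z$ is a directed cycle at $v$, then nonnegativity on $p_vz^nq_v$ for all $n$ implies nonnegativity on $z$. The cone is thus cut out by the finitely many embedded directed cycles.

Finally, exhaust $F$ by finite generating sets. Each has a nonzero nonnegative homomorphism. Normalize these and pass to a limit.
\end{proof}

Now assume (4). Make $S$ tight, and build $\Gamma$ for $\LL=S$ as in Section~\ref{sec:graph}. The graph and the gates stay fixed from now on. By Proposition~\ref{prop:graph}, the directed cycles at any gate represent elements of one $P_R$ whose closed orbits miss $S$.

Apply the proof of Theorem~\ref{thm:class} with $\eta=0$, and add the level $\Sigma$ given by Proposition~\ref{prop:step}. The map $f$ lifts to a real function on $M\ssm S$, which is proper because $\dot f\ge\dot w$. So the new leaves are compact. We obtain a tight tower $\LL_0\supset S$ of depth zero. By Lemmas~\ref{lem:cocycle} and~\ref{lem:zero}, its set $K$ is carried by the union $\Gamma_0$ of the directed cycles of $\Gamma$.

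Inductively, suppose that $\LL_i$ is a tight tower for some blowup of $\phi$. Suppose that its set $K$ is carried by a subgraph $\Gamma_i\subset\Gamma$ that is a union of directed cycles. We construct $\LL_{i+1}$ and $\Gamma_{i+1}$ in four steps. At each moment, $U$ and $K$ refer to the current tower.

Call the components of $\wt\Gamma_i$ \emph{colors}. Each lifted occupied prong has the color of its line. Each orbit of $\wt K\ssm\wt\Omega$ has the color of the gates it visits. This is well defined, because by (C1) and (C2) any two visits are joined to a common later visit or to a common stable prong. An orbit lying on a prong has the color of that prong. Every orbit crosses the interior of a gate, so color is locally constant on $\wt K\ssm\wt\Omega$.

\subsection*{Step 1}
We first arrange that all occupied prongs at each lifted special orbit have the same color.

Let $p$ be an unoccupied stable prong of a special orbit $\gamma\subset K$. Let $p^U$ be the set of points of $p$ whose forward orbits stay in $U$. The orbits of $p$ form a circle, each of them meets $\LL_i$, and the last intersection point varies continuously. So $\gamma\cup p^U$ is closed in $U$. Define $p^U$ symmetrically for unstable prongs. The sets $p^U$ are pairwise disjoint and miss $K$. Let $X$ be the union of all the sets $\gamma\cup p^U$.

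The unoccupied prongs cut a meridian disk at $\gamma$ into \emph{sectors}. Label the sectors by integers, so that two have the same label exactly when they are related by rotation. Weight each $p^U$ by the jump in the label across it. This makes $X$ a locally finite $2$--cycle, and we let $\xi\in H^1(U;\Z)$ be the dual class.

The $\Z$--cover of $\xi$ is obtained by cutting and regluing along $X$. So the sheet number is a locally constant equivariant function $h$ over $U\ssm X$. Near a lift of $\gamma$ it equals the label plus a constant. The class $\xi$ vanishes on the special orbits in $K$. The function $h$ is constant along orbits of $K\ssm\Omega$, and it agrees on adjacent occupied prongs. Hence it is a height function for $\xi$. At an orbit $\gamma$ with an unoccupied prong, its runs of occupied prongs are exactly the sets of prongs inside the sectors.

Apply Proposition~\ref{prop:step} and add the resulting level. The graph $\Gamma_i$ still carries $K$. Let $\beta\subset K$ be a special orbit arising from $\gamma$. By (c), either all prongs of $\gamma$ were occupied, or the occupied prongs of $\beta$ lie in a single sector of $\gamma$. In both cases they are joined by a chain of adjacent prongs that were occupied before this step. By (C3), they have the same color.

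\subsection*{Step 2}
We next construct a class near $K$.

Let $x_n\in\wt K\ssm\wt\Omega$ converge to a point of a lifted special orbit $\wt\beta$. The orbit of $x_n$ leaves the lifted tube, forward or backward, after a time tending to infinity. Translate the exit points by elements that preserve $\wt\beta$ and each of its prongs. Then they subconverge to a point on an occupied prong, whose color these elements preserve.

Two things follow. A special orbit with no occupied prong is isolated in $K$. On the rest of $\wt K$, color extends to a locally constant function, by Step 1.

For each component $\Delta$ of $\Gamma_i$, choose a color $\wt\Delta$ over it. Its stabilizer $G_\Delta$ is the image of $\pi_1(\Delta)$. The homomorphisms $G_\Delta\to\R$ that are nonnegative on directed cycles form a nonzero rational cone. If $\Delta$ contains a gate, this follows from (4) and Lemma~\ref{lem:cone}. Otherwise $\Delta$ is a prong loop and $G_\Delta\cong\Z$. Choose an integral $\alpha_\Delta$ in the relative interior of this cone. It is positive on some directed cycle of $\Delta$.

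Let $\wt\Lambda\subset\wt K$ be the set of points of color $\wt\Delta$. It is open and closed in $\wt K$, and it is disjoint from its translates by elements outside $G_\Delta$. So its image $\Lambda$ is open and closed in $K$ and lifts homeomorphically to $\wt M/G_\Delta$. A neighborhood of $\Lambda$ lifts as well. Restrict $\alpha_\Delta\in H^1(\wt M/G_\Delta;\Z)$ to that neighborhood. Around each special orbit with no occupied prong, take a class that is positive on the orbit.

Together these define a class $\alpha$ near $K$. It vanishes on all loops that are nullhomotopic in $M$, and it is nonnegative on the special orbits.

\subsection*{Step 3}
Add the two levels given by Proposition~\ref{prop:extend}. The set $K$ does not change, and there is now a class $\eta\in H^1(U;\Z)$ that agrees with $\alpha$ near $K$.

\subsection*{Step 4}
Let $c$ be the cocycle on $\Gamma_i$ given by Lemma~\ref{lem:cocycle} for the classes $\alpha_\Delta$. On $\wt\Delta$ it is the coboundary of a function $h_\Delta$ with $h_\Delta(gv)=h_\Delta(v)+\alpha_\Delta(g)$ for $g\in G_\Delta$. Over $\Lambda$, the $\Z$--cover of $\eta$ is the quotient of $\wt\Lambda\times\Z$ by the action
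\[g(x,k)=(gx,\,k-\alpha_\Delta(g)).\]
Give a visit $(x,k)$ the height $h_\Delta(v)+k$, where $v$ is the gate of $x$. Treat in the same way the occupied prongs whose loops have weight zero; $h_\Delta$ is constant on their lines. By (C1)--(C3), this is a height function induced by $c$.

Apply Proposition~\ref{prop:step} and add the resulting level to obtain $\LL_{i+1}$. Let $\Gamma_{i+1}$ be the union of the edges with $c=0$. It is a union of directed cycles, and it carries the new set $K$ by Lemma~\ref{lem:zero}. It omits at least one edge from every component of $\Gamma_i$. This completes the inductive step.

\begin{proof}[Completion of the proofs of Theorems~\ref{thm:main} and~\ref{thm:depth}]
Since $\Gamma$ is finite, there is a least $n\ge1$ with $\Gamma_n=\emptyset$. The set $K$ of $\LL_n$ is then contained in $\Omega$. Suppose that it contains a special orbit. By (a), this orbit arises from one on which the last class $\eta$ vanishes. By Step 2, that orbit has an occupied prong. The loop of this prong has weight zero, so it lies in $\Gamma_n$, which is absurd.

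Hence $K=\emptyset$. By (d), the last map $f$ has no critical values. In place of the last level we use all the fibers of $f$. By Lemma~\ref{lem:level}, we obtain a transverse foliation containing $S$, of depth at most $4n$. This proves $(4)\Rightarrow(1)$.

It remains to prove the upper bound in Theorem~\ref{thm:depth}. We may assume that $\ell=\ell(\phi)$ is finite. An obstructed horseshoe satisfies $F'=F$, and $F_1\subset F_2$ implies $F_1'\subset F_2'$. So no horseshoe is obstructed and the construction applies.

Suppose that a gate lies in $\Gamma_i$. For $j\le i$, let $F_j\subset P_R$ be the set of elements represented by directed cycles of $\Gamma_j$ based at this gate. Each $\alpha_\Delta$ was chosen in the relative interior of its cone. So a directed cycle killed by $\alpha_\Delta$ is killed by the whole cone, and Lemma~\ref{lem:cone} gives $F_{j+1}\subset F_j'$. Hence $\emptyset\ne F_i\subset P_R^{(i)}$, and so $i<\ell$.

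Thus $\Gamma_\ell$ consists only of prong loops, and $\Gamma_{\ell+1}=\emptyset$. Therefore $n\le\ell+1$.
\end{proof}

\section{Applications}

\subsection{Finite covers}
\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Let $M_0\to M$ be the cover. The lifted flow has the same orbit space as $\phi$, and by Theorem~\ref{thm:main} it has no obstructed horseshoe. Let $F$ be a horseshoe of $\phi$. Put $G=\langle F\rangle$ and $G_0=G\cap\pi_1(M_0)$.

The Schreier graph of $G_0$ in $G$ with respect to $F$ is finite and strongly connected. Its based directed cycles represent elements of $P_R\cap\pi_1(M_0)$. By Lemma~\ref{lem:cone}, there is a homomorphism $\alpha\colon G_0\to\Z$ that is nonnegative on all directed cycles and positive on some based one.

The transfer of $\alpha$ is a homomorphism $G\to\Z$. Its value on a positive word in $F$ is the sum of the values of $\alpha$ on the directed cycles that cover the word. So it is nonnegative on $F$ and nonzero. Thus $F$ is unobstructed, and Theorem~\ref{thm:main} applies to $\phi$.
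\end{proof}

\subsection{A surface that cannot be completed}
We perform Fried surgery \cite{Fri83} on one orbit of a Smale horseshoe. The construction is suggested by the work of Bonatti and Iakovoglou on the effect of surgery on Anosov flows \cite{BI}.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
We start with a suspension flow that has an almost transverse surface missing a Smale horseshoe.

Glue four unit squares by translations, according to the permutation $(1234)$ horizontally and $(1243)$ vertically. The result is a closed surface $X$ of genus two with one horizontal cylinder $A$ and one vertical cylinder $B$. Fix a large integer $n$. Let $\Phi_A$ and $\Phi_B$ be the affine twists $(x,y)\mapsto(x+4ny,y)$ of $A$ and $(x,y)\mapsto(x,y+4nx)$ of $B$. Then $\Phi=\Phi_A\Phi_B$ is pseudo-Anosov \cite{Thu88}, and its derivative is symmetric with positive eigenvalues. Let $\phi$ be the suspension flow on the mapping torus $M$.

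Choose a primitive class in $H^1(X;\Z)$ that vanishes on the cores of both cylinders. In its $\Z$--cover, with deck generator $\sigma$, the closed cylinders lift to families $A_j=\sigma^jA_0$ and $B_j=\sigma^jB_0$. Index them so that the squares of $A_0$ lie in cylinders $B_j$ with $0\le j\le e$, and both extremes occur. Lift the twists so that they preserve each $A_j$ and each $B_j$, respectively, and let $\Psi$ be $\sigma^{-e}$ times the resulting lift of $\Phi$. Then $\Psi$ maps $\bigcup_{j\le0}A_j$ into itself.

So if $\wh x$ lifts a point of period $m$, then $\Psi^m\wh x=\sigma^{-k}\wh x$ with $k\ge0$. The mapping torus of $\Psi$ is a $\Z$--cover of $M$, and $k$ is the value on the closed orbit of a class $\eta\in H^1(M;\Z)$ defining this cover. Thus $\eta$ is nonzero and nonnegative. By Theorem~\ref{thm:class}, it is dual to a nonempty closed almost transverse surface $S$. This surface misses every regular closed orbit on which $\eta$ vanishes.

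Take squares $Q_0\subset A_0\cap B_e$ and $Q_1\subset B_e\cap A_e$. Suppose that $(x,y)\in Q_0$ and that $4nx$ and $4ny$ have suitable integer residues modulo $4$. Then the first twist moves this point to the same position in $Q_1$, and the second moves it to the same position in $\sigma^eQ_0$. So the fixed points of $\Psi$ in $Q_0$ include a grid of mesh $1/n$.

Two neighboring fixed points near the center of $Q_0$ are opposite corners of a rectangle $R\subset Q_0$ with stable and unstable sides. At each of these corners, $\Psi$ maps a vertical strip of $R$ onto a horizontal strip, preserving both orientations. Suspending the two strips gives a horseshoe $\Lambda$ in a genus two handlebody $H\subset M$, and $\eta$ vanishes on all of its closed orbits. Name these orbits by words in $a$ and $b$, where $a$ and $b$ are the orbits of the two corners.

\smallskip
Let $\gamma=aabb$. Let $\mu$ be a meridian of $\gamma$, and let $\lambda$ be the longitude given by its unstable leaf. Fried surgery with slope $\mu+k\lambda$ gives a pseudo-Anosov flow $\phi'$ on a manifold $M'$. It is unchanged away from $\gamma$, so $S$ is still almost transverse. The manifold $M\ssm\gamma$ fibers with pseudo-Anosov monodromy. So by Thurston's hyperbolization and Dehn filling theorems, $M'$ is hyperbolic for large $|k|$. Fix such a $k$ with $|k|\ge2$.

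The handlebody $H$ is a thickened Lorenz template \cite{BW}, and $H_1(H\ssm\gamma)$ has basis $a,b,\mu$. We compute linking numbers in the standard embedding of the template in $S^3$. Along the branch line, the relevant periodic points are ordered as follows:
\[a<aabb<ab<abba<baab<ba<bbaa<b.\]
Counting crossings shows that $a$ and $b$ have linking number $0$ with $\gamma$, that $ab$ has linking number $2$, and that $\gamma$ has writhe $3$. For a suitable orientation of $\mu$, this gives
\begin{equation}\label{eq:link}
[ab]=a+b+2\mu,\qquad \lambda=2a+2b+3\mu=2[ab]-\mu.
\end{equation}

Suppose that $\phi'$ is almost transverse to a finite depth foliation. Let $\Lambda'$ be the union of $\Lambda\ssm\gamma$ and the core of the surgery. It is compact and contains no singular orbit. As in Section~\ref{sec:nec}, choose a leaf $L$ that meets $\Lambda'$ while $Y=\ol L\ssm L$ does not. Closed orbits other than the core are dense in $\Lambda'$, so one of them, say $z$, crosses $L$.

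Draw the stable and unstable segments of $R$ through the points of finitely many closed orbits of $\Lambda\ssm\gamma$. Include $a$, $b$, $ab$ and $z$, and enough others to separate the four points of $\gamma\cap R$. The resulting grid misses $\gamma$, and its vertices lie in $\Lambda$. The union $\mathcal G$ of the grid with the orbits $a$ and $b$ is a connected graph whose fundamental group surjects onto $\pi_1(H\ssm\gamma)$.

Consider a component of the preimage of $\mathcal G$ in $\wt M'$. Adjacent vertices lie on equal or asymptotic orbits of $\wt\Lambda'$, and $\wt\Lambda'$ has a uniform neighborhood disjoint from $\wt Y$. So all its vertices lie in one component $\wt U$ of $\wt M'\ssm\wt Y$. Therefore $\pi_1(H\ssm\gamma)$ maps into $\operatorname{Stab}(\wt U)$, and $\alpha_L$ pulls back to a homomorphism $\alpha\colon H_1(H\ssm\gamma)\to\Z$. This homomorphism is nonnegative on $a$, $b$ and $ab$, is positive on $z$, and kills the surgery slope.

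By \eqref{eq:link}, we have $\alpha(\lambda)\ge3\alpha(\mu)$ and $\alpha(\lambda)\ge-\alpha(\mu)$. Hence
\[\alpha(\lambda)\ge|\alpha(\mu)|=|k|\,|\alpha(\lambda)|.\]
So $\alpha(\lambda)=\alpha(\mu)=0$. Then \eqref{eq:link} forces $\alpha(a)=\alpha(b)=0$. Thus $\alpha=0$, contradicting $\alpha(z)>0$.
\end{proof}

\end{document}
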